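\documentclass[reqno,10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ee}{\mathbf e}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Collisionless shock profiles]{Existence of Collisionless shock profiles for the Vlasov--Maxwell system in oblique magnetic fields}
\author{Claude}
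\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth steady planar shocks for the Vlasov--Maxwell system of a pair plasma, relativistic or not, at every oblique angle between the magnetic field and the shock normal. The upstream distribution is prescribed. It is supported in a cone around the field, decreases with the pitch angle, is analytic in $|p|$, and has a power-law tail. For each Mach number slightly above one, we connect it to a uniform state with larger density, magnetic field and entropy. No collisions or friction are added: the plasma relaxes by nonlinear phase mixing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shocks in space plasmas are far thinner than the mean free path, so collisions cannot account for their structure. A basic question, which goes back to Morawetz and Sagdeev (\cite{Mor,Sag}), is whether the collisionless equations have shock profiles at all. Is there a steady planar solution of the Vlasov--Maxwell system in which the plasma flows from one uniform magnetized state into another, with a compressed magnetic field? The equations are reversible and conserve entropy, whereas a shock should increase it. For this reason it has recently been argued that a rigorous theory of collisionless shocks may have to go beyond the Vlasov equation (\cite{Bret}).

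We study this question for two species of unit mass and charges $\pm1$. The distributions $f_\pm(x,p)\ge0$ and the fields $E(x),B(x)$ depend on one space variable $x=x_1\in\R$ and on the momentum $p\in\R^3$. They solve
\begin{equation}\label{VM}
\begin{gathered}
v_1\p_xf_\pm\pm(E+v\times B)\cdot\nabla_pf_\pm=0,\qquad \nabla\times E=0,\qquad \nabla\cdot B=0,\\
\nabla\cdot E=\int(f_+-f_-)\dd p,\qquad \nabla\times B=\int v(f_+-f_-)\dd p .
\end{gathered}
\end{equation}
The velocity is $v=\mathsf v(|p|)p/|p|$, with either $\mathsf v(r)=r$ or $\mathsf v(r)=r/\sqrt{1+r^2}$.

We work in the de Hoffmann--Teller frame \cite{HT}, in which the plasma streams along the magnetic field. It enters from $x=-\infty$, where we prescribe
\begin{equation}\label{inflow}
f_\pm\to F_0(p),\qquad E\to0,\qquad B\to B^0=B_1(1,0,b_0),\qquad b_0=\tan\Theta .
\end{equation}
Here $B_1>0$ and $0<\Theta<\pi/2$. The function $F_0$ is \emph{gyrotropic}, that is, invariant under rotations about $B^0$. Nothing is prescribed at $x=+\infty$.

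\subsection{Informal statement of the Main theorem}

The precise statement is Theorem \ref{main} in Section \ref{sec:main}.

\begin{theorem}[Rough version of the Main theorem]
Let $F_0$ be supported in a forward cone around $B^0$, decreasing in the pitch angle, and analytic in $|p|$. Suppose that the particles with $|p|>r$ carry a pressure $\sim r^{-\alpha}$ as $r\to\infty$, where $0<\alpha<2$. Let the Mach number $M$ be slightly larger than one.

(1) Existence. Problem \eqref{VM}--\eqref{inflow} has a smooth solution of amplitude $\sim M-1$ and width $\sim(M-1)^{-1/\alpha}$.

(2) Relaxation. As $x\to+\infty$, the field converges and $f_\pm$ converges weakly to a uniform equilibrium. This equilibrium has Mach number less than one, and strictly larger density, field strength and entropy flux.
\end{theorem}

\begin{remark}
For $v=p$, examples are the drifting kappa distributions
\[
F_0(p)=e^{-r_0/|p|}\,\varphi(\cos\chi)\,\big(1+|p-p_0|^2/T\big)^{-\kappa-1},\qquad \tfrac32<\kappa<\tfrac52,\quad \alpha=2\kappa-3 .
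\]
Here $r_0,T>0$, $p_0$ is a positive multiple of $B^0$, $\chi$ is the angle between $p$ and $B^0$, and $\varphi$ is a smooth cutoff with $\varphi'>0$ where $\varphi>0$. The distribution stays fixed as $M\downarrow1$; only $B_1$ varies.
\end{remark}

\begin{remark}
The entropy flux is the same at every finite $x$. It increases only in the weak limit $x\to+\infty$. Conservation of entropy is therefore no obstruction to shock profiles in the Vlasov description.
\end{remark}

\begin{remark}
The proof needs equal masses, small amplitude, and the cone condition, which excludes reflected particles. We make no claim about the stability in time of the profile or of its end states.
\end{remark}

\subsection{Novelties, Difficulties, and Ideas}

In a cold plasma one finds solitary waves, which return to the upstream state (\cite{AA}). Morawetz \cite{Mor} added a thermal spread and, by an expansion in the mass ratio, obtained a transition from a uniform state to an undamped wave train. Sagdeev \cite{Sag} obtained damped wave trains by adding friction. The Vlasov--Poisson system does have electrostatic fronts supported by trapped particles (\cite{MJ}), and Suzuki, Takayama and Zhang \cite{STZ} give necessary and sufficient conditions for them. They involve neither a magnetic field nor phase mixing. With collisions, weak shock profiles were constructed in \cite{CN,ABN}.

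The mechanism used here, gyrophase mixing, is known in physics as kinematic relaxation and has been observed (\cite{Bal}). The closest work is that of Vanthieghem and Levinson \cite{VL}, who compute steady perpendicular pair-plasma shocks numerically with finitely many cold beams. We use the same kind of mirror symmetry between the species (see also \cite{AlAr}). To our knowledge, no solution of \eqref{VM} with nonzero mass flux had been proved to connect two uniform states with different magnetic fields.

\smallskip
(a) The \emph{first difficulty} is to find a dissipation that acts on a wide front. A front of width $1/w$ resonates with the particles of gyroradius about $1/w$, which carry a pressure $\sim w^\alpha$. To leading order they produce a one-sided derivative $\p^\alpha$, and the profile solves $\p^\alpha\Psi=\Psi-\Psi^2$. For $\alpha<1$ this fractional Burgers profile is known (\cite{AHS}).

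\smallskip
(b) The \emph{second difficulty} is to prove relaxation for all $x$. With $x$ as time, this is a nonlinear Landau damping problem for particles on closed orbits. All harmonics of the gyrophase are coupled, so the convolution structure of the homogeneous problem \cite{MV} is lost. The nonlinear results for closed orbits in \cite{CL,FRS} hold on long but finite time intervals.

We use the fact that $|p|$ enters the trajectories only through a dilation of $x$. This lets us continue the solution to a complex sector in $x$, in the spirit of dilation analyticity (\cite{AC}). The opening of the sector decreases slowly, like the radius of analyticity in \cite{MV}. Each particle is followed along a complex path on which its gyrophase stays real, a classical device in the study of adiabatic invariants (\cite[\S51]{LL}). This shows that the moments of $f$ are bounded in the sector. Cauchy's estimate and the Vlasov equation then turn boundedness into decay.

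\smallskip
(c) The \emph{third difficulty} is that the trajectories meet the boundary of the sector at a small angle, which costs a power of $|x|$. A fixed point argument cannot afford this loss. We remove it by showing that the response kernel of the perturbed plasma still decays (Proposition \ref{mix}).

\section{Main Results}\label{sec:main}

\begin{definition}\label{adm}
Let $\chi$ be the angle between $p$ and $B^0$. We call $F_0(p)=F(|p|,\cos\chi)$ admissible with exponent $\alpha\in(0,2)$ if there are $\chi_0\in(0,\frac\pi2-\Theta)$ and $\phi_0\in(0,\frac\pi4)$ with the following properties.

(a) For $r>0$, we have $F(r,\cos\chi)=0$ if $\chi\ge\chi_0$, and $\p_\chi[F(r,\cos\chi)]<0$ if $0<\chi<\chi_0$.

(b) For every $j$, the map $r\mapsto F(r,\cdot)\in C^j[-1,1]$ is holomorphic in $|\arg r|<\phi_0$, and is $O(|r|^j)$ as $r\to0$ in this sector.

(c) $\mathsf v(r)r^{4+\alpha}F(r,\cdot)$ has a nonzero limit in $C^1[-1,1]$ as $r\to\infty$ in this sector.
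\end{definition}

Consider a uniform state $f_\pm=F$ that is gyrotropic about a field $B$ making the angle $\Theta$ with the $x$-axis. Let $p_\parallel,p_\perp$ be the components of $p$ along and across $B$. We define the Mach number by
\begin{equation}\label{Mach}
M^2=\frac2{|B|^2}\int\frac{|v|}{|p|}\Big[\Big(p_\parallel^2-\frac{p_\perp^2}2\Big)\cos^2\Theta-\Big(p_\perp^2+\frac{p_\perp^4}{4p_\parallel^2}\Big)\sin^2\Theta\Big]F\dd p .
\end{equation}
Lemma \ref{lin} shows that $M^2>0$ for admissible $F_0$, and that $M=1$ is the condition for long magnetosonic waves to stand in the flow. For a cold nonrelativistic beam, $M$ is the normal flow speed divided by the Alfv\'en speed. Since $M$ is proportional to $1/B_1$, every value of $M$ occurs for a given $F_0$.

We write $\p^{-\alpha}g(x)=\Gamma(\alpha)^{-1}\int_0^\infty t^{\alpha-1}g(x-t)\dd t$ and denote its inverse by $\p^\alpha$. By Lemma \ref{burgers}, there is a solution of
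\begin{equation}\label{Psi}
\p^\alpha\Psi=\Psi-\Psi^2,\qquad \Psi=e^x+O(e^{2x})\ \text{ as }x\to-\infty,\qquad \Psi(+\infty)=1 .
\end{equation}
Throughout the paper,
\begin{equation}\label{exponents}
\gamma=\tfrac14\min(\alpha,1),\qquad N=\gamma/16,\qquad \sigma=N/40 .
\end{equation}

\begin{theorem}[Main theorem]\label{main}
Let $0<\Theta<\pi/2$ and let $F_0$ be admissible. There is $\e_0>0$ such that, whenever $\e:=1-M^{-2}\in(0,\e_0)$, problem \eqref{VM}--\eqref{inflow} has a $C^\infty$ solution of the form
\begin{equation}\label{ansatz}
E=0,\qquad B=B_1(1,0,b(x)),\qquad f_+=f\ge0,\qquad f_-(x,p)=f(x,p_1,-p_2,p_3),
\end{equation}
with $p_1\ge c|p|$ on the support of $f$. It has the following properties, in which $c,C,q>0$ do not depend on $\e$.

(1) Profile. There is $w$ with $c\le w\e^{-1/\alpha}\le C$ such that $b(x)=b_0+\frac\e q\Psi_\e(wB_1x)$, where $\Psi_\e\to\Psi$ uniformly on $\R$ as $\e\to0$, and
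\[
|\Psi_\e(X)|\le Ce^X\quad(X\le0),\qquad |\Psi_\e(X)-\Psi_\e(+\infty)|\le CX^{-N}\quad(X>0).
\]

(2) End states. As $x\to-\infty$, $f(x,\cdot)\to F_0$ uniformly. As $x\to+\infty$, $B\to B^\infty$ and $f(x,\cdot)\rightharpoonup F_\infty$ weakly in $L^1((1+|p||v|)\dd p)$. The limit $F_\infty$ is gyrotropic about $B^\infty$.

(3) Jump conditions. The two end states have the same fluxes
\begin{equation}\label{flux}
\int v_1\varphi(|p|)f\dd p\quad(\varphi\in L^\infty),\qquad 2\int v_1p_1f\dd p+\frac{B_3^2}2,\qquad 2\int v_1p_3f\dd p-B_1B_3 .
\end{equation}
Moreover $|B^\infty|>|B^0|$ and $\int F_\infty>\int F_0$. The downstream Mach number satisfies $M_\infty^2=1-\e+o(\e)<1$, and
\begin{equation}\label{entropy}
-\int v_1F_\infty\log F_\infty\dd p>-\int v_1F_0\log F_0\dd p .
\end{equation}
\end{theorem}

Existence and part (1) are proved at the end of Section \ref{sec:steady}. The remaining parts are proved in Section \ref{sec:asym}.

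\section{Particle Trajectory}

\subsection{Real trajectories}

Assume \eqref{ansatz}. The reflection $p_2\mapsto-p_2$ changes the sign of $(v\times B)\cdot\nabla_p$, so $f_-$ solves its Vlasov equation whenever $f$ does. The charge vanishes, and Maxwell's equations reduce to $B_1b'=-2\int v_2f\dd p$. The Vlasov equation gives $\frac{\mathrm d}{\mathrm dx}\int v_1p_3f\dd p=-B_1\int v_2f\dd p$. Hence Maxwell's equations are equivalent to
\begin{equation}\label{ampere}
b-2B_1^{-2}\int v_1p_3f\dd p=\text{const}.
\end{equation}

From now on the space variable is $B_1x$, renamed $x$. Put $r=|p|$, $k=1/r$, $n=p/r$ and $z=(n_2,n_3)$. Where $n_1>0$ we have $v_1\dd p=\mathsf v(r)r^2\dd r\dd z$. Along characteristics $k$ is constant and
\begin{equation}\label{zode}
n_2'=k(n_3/n_1-b),\qquad n_3'=-kn_2/n_1,\qquad n_1=\sqrt{1-|z|^2}.
\end{equation}
This flow preserves $\dd z$. Let $\bb=\sqrt{1+b^2}$, and define the pitch angle $\chi$ and the gyrophase $\vartheta$ by
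\[
\bb n_1=\cos\chi-b\sin\chi\cos\vartheta,\qquad n_2=\sin\chi\sin\vartheta,\qquad \bb n_3=b\cos\chi+\sin\chi\cos\vartheta .
\]
For constant $b$, \eqref{zode} reads $\chi'=0$, $\vartheta'=k\bb/n_1$. The action-angle variables are
\[
I=\frac{\sin^2\chi}{2\bb},\qquad \theta=\vartheta-b\tan\chi\sin\vartheta,\qquad u=\sqrt{2I}\,(\cos\theta,\sin\theta).
\]
Indeed $\dd I\dd\theta=n_1\sin\chi\dd\chi\dd\vartheta=\dd z$. On $\{0\le b\tan\chi<1\}$ the map $z\mapsto u$ is an area-preserving diffeomorphism onto a disc. It is analytic in $(z,b)$, also at $\chi=0$, because $\theta-\vartheta=-bn_2/\cos\chi$. For variable $b$, \eqref{zode} becomes
\begin{equation}\label{uode}
u'=k\,\omega(u,b)Ju+b'\,W(u,b),\qquad \omega=\frac{\bb^2}{\sqrt{1-2I\bb}},\qquad I=\frac{u\cdot u}2 .
\end{equation}
Here $J$ is the rotation by $\pi/2$, and $W=\p_bu$ at fixed $z$. The field $W$ is analytic and divergence free.

We write $\p_\theta=Ju\cdot\nabla_u$, and $\bar g$ for the mean of $g$ over $\theta$. By the divergence theorem,
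\begin{equation}\label{meanzero}
\overline{W\cdot\nabla g}=0\qquad\text{if $g$ is radial.}
\end{equation}
We have $n_1+bn_3=H(I,b):=\bb\sqrt{1-2I\bb}$ and $\p_IH=-\omega$. Differentiating in $b$ at fixed $z$ and using \eqref{meanzero}, we get
\begin{equation}\label{n3}
\bar n_3=\p_bH,\qquad \omega\,u\cdot W=\bar n_3-n_3 .
\end{equation}

The upstream distribution is encoded in the weight
\begin{equation}\label{weight}
m(k,I)=2B_*^{-2}\,\mathsf v(r)r^4F\big(r,\sqrt{1-2I\bb_0}\big),\qquad r=1/k,\quad \bb_0=\sqrt{1+b_0^2},
\end{equation}
where $B_*>0$ is fixed below. It vanishes for $I\ge I_*:=\sin^2\chi_0/(2\bb_0)$. Fix a closed disc $\mathbb D$ slightly larger than $\{I\le I_*\}$. An \emph{observable} is a bounded holomorphic function $g(u,b)$ on a complex neighbourhood of $\mathbb D\times\{b_0\}$. Only finitely many such neighbourhoods will be used, all invariant under real rotations.

Let $b=b_0+\beta$, where $\int|\beta'|$ is small and $\beta$ decays exponentially at $-\infty$ with all its derivatives. For $a\in\R$ and $u_0\in\mathbb D$, equation \eqref{uode} has exactly one solution with
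\begin{equation}\label{realorbit}
u(x)=e^{k\omega_0(x-a)J}u_0+o(1)\quad(x\to-\infty),\qquad \omega_0=\omega(u_0,b_0).
\end{equation}
The map $u_0\mapsto u(x)$ preserves area. With $I_0=u_0\cdot u_0/2$, we have $|I-I_0|\lesssim\int_{-\infty}^x|\beta'|$. We define $f$ by transporting $F_0$ along these trajectories, and we put
\begin{equation}\label{moments}
\M[g](x)=\iint m(k,I_0)\,g(u(x),b(x))\dd u_0\frac{\mathrm dk}k,\qquad Q_g(b)=\iint m(k,I)\,g(u,b)\dd u\frac{\mathrm dk}k .
\end{equation}
The moment $\M[g]$ does not depend on $a$. It would equal $Q_g(b(x))$ if $I$ were conserved, and we write
\[
\E_g[\beta](x)=\M[g](x)-Q_g(b(x))
\]
for the error. With $Q=Q_{n_3}$, equation \eqref{ampere} becomes
\begin{equation}\label{closed}
(B_1/B_*)^2\beta=Q(b_0+\beta)-Q(b_0)+\E_{n_3}[\beta].
\end{equation}

Expand $n_3=\sum_jc_j(I)e^{ij\theta}$ at $b=b_0$, and set
\begin{equation}\label{rho}
\rho(\xi)=\sum_{j\ge1}\int\frac{4\pi|c_j|^2}{\omega}(-\p_Im)\Big(\frac\xi{j\omega},I\Big)\dd I,\qquad D(\lambda)=\int_0^\infty\frac{\lambda^2}{\lambda^2+\xi^2}\,\rho(\xi)\frac{\mathrm d\xi}\xi .
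\end{equation}
The $c_j$ decay exponentially, and $\sum_{j\ge1}|c_j|^2>0$ for $I>0$. By Definition \ref{adm}, $\rho$ is therefore holomorphic in $|\arg\xi|<\phi_0$, positive on $(0,\infty)$ and rapidly decreasing. Moreover $\rho(\xi)\sim\rho_0\xi^\alpha$ at $0$, with $\rho_0>0$. The function $D$ is the Laplace symbol of the operator
\[
\mathcal D\beta(x)=\int_0^\infty\beta'(x-t)\int_0^\infty\rho(\xi)\cos(\xi t)\frac{\mathrm d\xi}\xi\dd t .
\]

\begin{lemma}\label{lin}
(a) We have $Q'(b_0)=\int_0^\infty\rho\,\mathrm d\xi/\xi>0$ and $Q''(b_0)<0$. If $B_*$ is chosen so that $Q'(b_0)=1$, then $M=B_*/B_1$.

(b) For real $\zeta\to0$, $\E_{n_3}[\zeta\beta](x)=-\zeta\mathcal D\beta(x)+o(\zeta)$. If $\beta'=O(e^x)$, then $\E_{n_3}[\beta](x)=-\mathcal D\beta(x)+o(e^x)$ as $x\to-\infty$.
\end{lemma}

\begin{proof}
(a) Write $Q(b)=\iint m(k,I(z,b))\,n_3\dd z\,\mathrm dk/k$. By \eqref{n3},
\[
Q'(b_0)=\iint(-\p_Im)\frac{(n_3-\bar n_3)^2}\omega\dd u\frac{\mathrm dk}k=\int_0^\infty\rho\,\frac{\mathrm d\xi}\xi .
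\]
Also $Q^{(j)}=\iint m\,\p_b^{j+1}H$. A direct computation gives
\[
\p_b^2H(I,b_0)=\frac{\cos\chi}{\bb_0}\Big[\big(1-\tfrac12\tan^2\chi\big)\cos^2\Theta-\big(\tan^2\chi+\tfrac14\tan^4\chi\big)\sin^2\Theta\Big].
\]
The mean of $v_1$ over $\vartheta$ is $|v|\cos\chi/\bb_0$, so \eqref{Mach} says that $M^2=B_*^2Q'(b_0)/B_1^2$. Finally $H=\bb-\sum_{j\ge2}h_j\bb^j$ with $h_j=h_j(I)\ge0$, and hence
\[
\p_b^3H=\frac{b^3}{\bb^3}\p_\bb^3H+\frac{3b}{\bb^5}\big(\bb\,\p_\bb^2H-\p_\bb H\big)\le-\frac{3b}{\bb^5}<0 .
\]

(b) Use $u=u(x)$ as the integration variable. By \eqref{n3},
\[
\E_{n_3}=\iint\big(m(k,I_0)-m(k,I)\big)n_3\dd u\frac{\mathrm dk}k,\qquad I_0-I=\int_0^\infty\Big(\beta'\,\frac{n_3-\bar n_3}\omega\Big)(x-t)\dd t .
\]
In both limits, $u(x-t)\to e^{-k\omega tJ}u$ for fixed $k,t,u$. Divide by $\zeta$ or by $e^x$, apply dominated convergence, and integrate over $\theta$.
\end{proof}

We fix $B_*$ so that $Q'(b_0)=1$, and put $q=-Q''(b_0)/2>0$. On $(0,\infty)$ the function $D$ increases from $0$ to $1$, so we may define $w$ by
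\begin{equation}\label{w}
D(w)=\e .
\end{equation}
Then $\e\sim cw^\alpha$ (see Lemma \ref{kernel}). \emph{From now on $x$ and $k$ denote the rescaled variables $wx$ and $k/w$.} This leaves \eqref{zode}, \eqref{uode} and $Q_g$ unchanged. It replaces $m(k,I)$ by $m(wk,I)$, and $\mathcal D$ by $\e\mathcal D_\e$, where $\mathcal D_\e$ has the symbol $D_\e(\lambda)=D(w\lambda)/D(w)$.

\subsection{Complex trajectories}

Let $\delta\ll\phi_0$ be the constant fixed in Proposition \ref{profile}, whose proof does not use this subsection beyond its definitions. Put
\[
\begin{gathered}
\mathfrak g(x)=\delta(1+|x|^{-\sigma})-|\arg x|,\\
\Sigma_-=\{\re x<2\},\qquad S=\{|x|>1,\ \mathfrak g(x)>0\},\qquad \Sigma=\Sigma_-\cup S .
\end{gathered}
\]
The domain $\Sigma$ is star-shaped about $0$. Let $\Delta(x)=\operatorname{dist}(x,\p\Sigma)$ and $d=\min(1,\Delta)$. On $S$ we have $\Delta\gtrsim|x|\mathfrak g$.

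The \emph{standard path} to $x\in\Sigma_-$ is the horizontal half-line from $-\infty$. The standard path to $x\in S$ is $(-\infty,|x|/2]$ followed by the segment to $x$. On that half-line, and on that segment,
\begin{equation}\label{std}
\Delta(y)\gtrsim\Delta(x)+|x-y| .
\end{equation}

For a holomorphic function $g$ on $\Sigma$ with a limit $g_\infty$ as $x\to+\infty$, define
\[
|g|_\nu=|g_\infty|+\sup_{\Sigma_-}d^\nu|g|+\sup_Sd^\nu|x|^N|g-g_\infty|,\qquad \|g\|=|g|_0+|g'|_{1-\gamma}.
\]
Cauchy's estimate gives $|g'|_1\lesssim|g|_0$. Let $\X$ consist of those $g$ with $\|g\|<\infty$ that are $2\pi i$-periodic on $\Sigma_-$ and tend to $0$ as $\re x\to-\infty$. On $\Sigma_-$ they are power series in $e^x$. The space $\X$ is an algebra, with $\|gh\|\lesssim\|g\|\|h\|$. We call $g$ \emph{real} if it is real on $\R$. For $\beta\in\X$ and $j=1,2$, Schwarz's lemma and Cauchy's estimate give
\begin{equation}\label{derbeta}
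|\beta^{(j)}(y)|\lesssim\|\beta\|\,e^{\re y}d^{\gamma-j}\ \text{ on }\Sigma_-,\qquad |\beta^{(j)}(y)|\lesssim\|\beta\|\,|y|^{-N}d^\gamma\Delta^{-j}\ \text{ on }S .
\end{equation}

Until the end of Section \ref{sec:apriori} we assume that
\begin{equation}\label{standing}
b=b_0+\beta,\qquad \beta=\zeta\beta_1,\qquad \beta_1\in\X\text{ real},\quad \zeta\in\C,\qquad \|\beta\|\le\eta .
\end{equation}
Here $\eta>0$ is small in terms of $\delta$. Neither $\eta$ nor any implicit constant depends on $w$.

For $x\in S$ put $a=0$, and for $x\in\Sigma_-$ put $a=x-1$. In both cases let $L=x-a$. We parametrize \eqref{uode} by a \emph{real} phase $s$ and let the position $y$ be complex:
\begin{equation}\label{code}
\begin{gathered}
\dot y=\frac1{k\,\omega(u,b(y))},\qquad \dot u=Ju+\beta'(y)\,\dot y\,W(u,b(y)),\\
y=a+\frac s{k\omega_0}+o(1),\qquad u=e^{sJ}u_0+o(1)\qquad(s\to-\infty).
\end{gathered}
\end{equation}
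Let $|\arg k|<\pi/4$. Since $\beta$ decays exponentially on the left, Picard iteration gives a unique solution near $s=-\infty$. It is holomorphic in the parameters, and the asymptotics may be differentiated. Note that $e^{sJ}$ is unitary on $\C^2$ and leaves $\omega$ invariant.

\begin{lemma}\label{orbit}
Let $x$ lie in $S$ or in $\Sigma_-$, and let $\tau>0$ and $u_0\in\mathbb D$. There is $k=K(\tau,x,u_0)$ for which the solution of \eqref{code} stays in $\Sigma$ for $s\le\tau$ and satisfies $y(\tau)=x$. The functions $K$ and $U=u(\tau)$ are smooth, holomorphic in $(x,\zeta)$, and real for real $(x,\zeta)$. They satisfy
\begin{equation}\label{KU}
|U-e^{\tau J}u_0|\lesssim\eta,\qquad K\omega(U,b(x))L=\tau\big(1+O(\eta|L|^{-N/2})\big),\qquad \tau\p_\tau\log K=1+O(\eta).
\end{equation}
\end{lemma}

\begin{proof}
Write $Y=y-a$ and $\jb Y=1+|Y|$. Call a solution of \eqref{code} \emph{good} if it stays in $\Sigma$ for $s\le\tau$, ends at $y(\tau)=x$, and satisfies
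\[
V:=\int\jb Y^{N/2}|\beta'(y)||\mathrm dy|<\eta^{1/2}.
\]

\textbf{Step 1. Shape of a good orbit.} We have $|u-e^{sJ}u_0|\lesssim V$ and $|\mathrm d\omega|\lesssim|\beta'||\mathrm dy|$. Thus $\dot y=(k\omega_0)^{-1}(1+O(V))$. While $\re Y\le\frac12$, \eqref{derbeta} gives $\omega-\omega_0=O(\eta e^{\re y})$, and so $Y=s/(k\omega_0)+O(\eta)$. In particular $Y(0)=O(\eta)$. For $s\ge0$ we have $|s\ddot y|\lesssim\jb Y|\beta'||\dot y|$. Hence
\begin{equation}\label{shape}
|s\dot y-Y|=\Big|-Y(0)+\int_0^ss'\ddot y\dd s'\Big|\lesssim(\eta+V)\jb Y^{1-N/2}.
\end{equation}

If $x\in\Sigma_-$, then $\arg\dot y=O(\eta^{1/2})$, so $\Delta(y)\gtrsim|x-y|$. If $x\in S$, the orbit lies in $\{\re y\le1\}$ until $|y|=1$ at some $s>0$. After that, \eqref{shape} shows that $|y|$ increases and that $\mathrm d\mathfrak g/\mathrm d\log|y|\le-\frac12\sigma\delta|y|^{-\sigma}$. Since $\mathfrak g(x)>0$,
\begin{equation}\label{gap}
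\mathfrak g(y)\ge\tfrac\delta2\big(|y|^{-\sigma}-|x|^{-\sigma}\big),\qquad\text{and so}\qquad \Delta(y)\gtrsim|y|^{-\sigma}\min(|y|,|x-y|).
\end{equation}

Put $\varrho=\min(\jb Y,|x-y|)$. In both cases we claim that
\begin{equation}\label{pathint}
\sup\varrho|\beta'|+\int\big(\jb Y^{N/2}|\beta'|+\varrho|\beta''|\big)|\mathrm dy|\lesssim\eta .
\end{equation}
For $x\in\Sigma_-$, and for the part of the orbit in $\{\re y\le1\}$, this is immediate from \eqref{derbeta}. For $1\le|y|\le|x|/2$, \eqref{derbeta} and \eqref{gap} give $|\beta^{(j)}|\lesssim\eta|y|^{-N-j+j\sigma}$. For $|y|\ge|x|/2$ they give $|\beta^{(j)}|\lesssim\eta|x|^{-N+j\sigma}\min(1,t)^\gamma t^{-j}$, where $t=|x-y|$. As $2\sigma<N/2$, \eqref{pathint} follows. In particular $V\lesssim\eta$, and we obtain the first two estimates in \eqref{KU}.

\textbf{Step 2. Nondegeneracy.} Let $(y_k,u_k)=-k\p_k(y,u)$ at fixed $s$. Then $y_k-Y\to0$ and $u_k\to0$ as $s\to-\infty$, and
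\[
\begin{aligned}
|\dot y_k-\dot y|&\lesssim\big(|u_k|+|\beta'||y_k|\big)|\dot y|,\\
\Big|\frac{\mathrm d}{\mathrm ds}(e^{-sJ}u_k)\Big|&\lesssim\Big(|\beta'|(1+|u_k|)+(|\beta''|+|\beta'|^2)|y_k|\Big)|\dot y| .
\end{aligned}
\]
As long as $|y_k|\le2\jb Y$, Gronwall's inequality and Fubini's theorem give
\[
|y_k-Y|(s)\lesssim\int_{-\infty}^s\Big[\jb Y|\beta'|+|y(s)-y|\Big(|\beta'|+\jb Y\big(|\beta''|+|\beta'|^2\big)\Big)\Big]|\mathrm dy| .
\]
Negative phases contribute $O(\eta\jb{Y(s)})$, by the exponential decay in \eqref{derbeta}. At phases between $0$ and $s$ we have $\jb Y\lesssim\jb{Y(s)}$ and $|y(s)-y|\jb Y\lesssim\jb{Y(s)}\varrho$. So \eqref{pathint} yields $|y_k-Y|\lesssim\eta\jb Y$. By continuity this holds up to $s=\tau$, that is,
\begin{equation}\label{nondeg}
-k\p_ky(\tau)=L(1+O(\eta)).
\end{equation}

\textbf{Step 3. Continuation.} Replace $\beta$ by $t\beta$, $0\le t\le1$. For $t=0$, the value $k=\tau/(\omega_0L)$ gives a good orbit. By \eqref{nondeg} and the implicit function theorem, a branch of good orbits can be continued locally in $t$. By Step 1, along this branch $k$ stays in a compact subset of $\{|\arg k|<\pi/4\}$, the orbits stay away from $\p\Sigma$, and $V\lesssim\eta$. So a limit of good orbits is good, and the branch reaches $t=1$. The implicit function theorem also gives the regularity of $K$, and $\p_\tau\log K=\dot y(\tau)/y_k(\tau)$. Together with \eqref{shape} and \eqref{nondeg}, this proves the last estimate in \eqref{KU}.
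\end{proof}

We now allow any weight $m(k,I)$ that is continuous, holomorphic in $|\arg k|<\phi_0$, zero for $I\ge I_*$, and $O(\min(|k|^\alpha,|k|^{-2}))$. For a holomorphic $g(k,u,x)$ we define
\begin{equation}\label{cmoment}
\M[g](x)=\int_{\mathbb D}\int_0^\infty m(K,I_0)\,g(K,U,x)\,\p_\tau\log K\dd\tau\dd u_0 .
\end{equation}
This is holomorphic in $(x,\zeta)$ on $S$ and on $\Sigma_-$.

For real $(x,\zeta)$, the map $\tau\mapsto K$ is an increasing bijection of $(0,\infty)$, and \eqref{code} is equivalent to \eqref{uode}, \eqref{realorbit}. So \eqref{cmoment} coincides with \eqref{moments} when $g=g(u,b(x))$ is an observable. By the identity theorem, the two definitions then agree on $\Sigma_-\cap S$. Thus $\M[g]$ is holomorphic on $\Sigma$, and periodic on $\Sigma_-$. Its value at $e^x=0$ is $Q_g(b_0)$ for real $\zeta$, and hence for all $\zeta$.

We say that $m$ has \emph{scale} $\mu>0$ if $|m|\le\exp(-c|k|/\mu-c\mu/|k|)$, for a fixed $c>0$. Multiplying $m$ by an integer power of $k/\mu$ only changes the constants. For such weights \eqref{KU} gives the \emph{trivial bound}
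\begin{equation}\label{trivial}
|\M[g](x)|\lesssim\sup_{\tau,u_0}\ |g(K,U,x)|\exp\Big(-\frac c2\Big(\frac{|K|}\mu+\frac\mu{|K|}\Big)\Big).
\end{equation}
We also have the Vlasov equation in the form
\begin{equation}\label{transport}
\frac{\mathrm d}{\mathrm dx}\M[g]=\M\big[\p_xg+k\omega\,\p_\theta g+\beta'W\cdot\nabla g\big].
\end{equation}
It holds on $S$ wherever the right side of \eqref{trivial} is locally bounded for $g$ and its gradient. Indeed, there $a=0$, so $(\p_x+K\omega\p_\tau)K=0$ and $(\p_x+K\omega\p_\tau)U=K\omega JU+\beta'W$. With $G=m(K,I_0)g(K,U,x)$, this gives
\[
\p_x(G\,\p_\tau\log K)-\p_\tau(G\,\p_x\log K)=\big[(\p_x+K\omega\p_\tau)G\big]\p_\tau\log K,
\]
and we integrate in $\tau$. If $g$ is a power of $k$ times an observable, \eqref{transport} extends to $\Sigma$ by analytic continuation.

\section{A Priori Estimate}\label{sec:apriori}

A function $A(u)$ is a \emph{harmonic of order $j$} if $\p_\theta A=ijA$. Every observable is the sum of its harmonics $g_j=\frac1{2\pi}\int_0^{2\pi}g(e^{\phi J}u,b)e^{-ij\phi}\dd\phi$. Shifting $\phi$ into the complex plane gives $|g_j|\lesssim e^{-c|j|}$ on a smaller neighbourhood.

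\subsection{Phase mixing}

The next estimate says that mean-zero moments decay at the same rate as $\beta-\beta_\infty$.

\begin{prop}\label{mix}
Assume \eqref{standing}. Let $m$ have scale $\mu$, and let $g$ be an observable with $\bar g=0$. Then
\[
|\M[g](x)|\lesssim(1+\mu^{-2N})|x|^{-N}\qquad\text{for }x\in S .
\]
\end{prop}

\begin{proof}
By \eqref{trivial} we may assume that $|x|$ is large and $\mu\ge|x|^{-1/2}$. Put
\[
\ell=|x|^{2\sigma},\qquad \ee=\frac x{\mu|x|},\qquad S_l=\{y\in S:\ |y-x|\le2l\ell/\mu\}\quad(l=0,1,2).
\]
Then $|x|^{-N}=\ell^{-20}$, and $y/x=1+O(|x|^{-1/4})$ on $S_2$.

\textbf{Step 1. Frozen variables.} Let $\hat u$ be the coordinate $u$ of the same point $z$, computed with $b_\infty=b_0+\beta_\infty$ in place of $b(y)$. Let $\tilde\beta=\beta-\beta_\infty$. On $S_2$, both $\tilde\beta$ and $\hat u-u$ are $O(|x|^{-N})$. Unless stated otherwise, the functions below are evaluated at $\hat u$.

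Let $X$ be the vector field $-\p_{n_2}$ in the coordinates $\hat u$, and let $\Omega=\ee k\,\omega(\hat u,b_\infty)$. By \eqref{zode}, identity \eqref{transport} for a function $G(k,\hat u)$ reads
\begin{equation}\label{frozen}
\ee\p_y\M[G]=\M[\Omega\,\p_\theta G]+\tilde\beta\,\M[\ee kXG].
\end{equation}
At the points $(K,U)$ that enter $\M(y)$ with $y\in S_2$, \eqref{KU} gives
\begin{equation}\label{imO}
|\Omega|\approx|k|/\mu,\qquad |\im\Omega|\lesssim\ell^{-10}|k|/\mu .
\end{equation}
So a factor $e^{it\Omega}$ with real $|t|\le2\ell^2$ does not affect the trivial bound on $S_2$.

\textbf{Step 2. Reduction to a kernel.} Let $A$ be a harmonic of order $j$, with $1\le|j|\le\ell$ and $|A|\le1$. Put $G_t=Ae^{it\Omega}$ and
\[
\mathcal K_l(t)=\max_{0\le\kappa\le40}\ \sup_{S_{l+1}}\big|\M[\ee kX(\Omega^{-\kappa}G_t)]\big|\qquad(l=0,1).
\]
We claim that for $y\in S_l$ and $|t|\le\ell^2$,
\begin{equation}\label{reduce}
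|\M[G_t](y)|\lesssim|x|^{-N}\Big(1+\mathcal K_l(t+j\ell)+\int_0^\ell\mathcal K_l(t+js)\dd s\Big).
\end{equation}
Along $y-s\ee$, $0\le s\le\ell$, the gap $\mathfrak g$ increases at a rate $\gtrsim|\ee||x|^{-1-\sigma}$. Hence $S_{l+1}$ contains this segment and the disc of radius $c|x|^\sigma|\ee|$ about $y-\ell\ee$. Integrating \eqref{frozen} along the segment gives
\[
\M[G_t](y)=\M[G_{t+j\ell}](y-\ell\ee)+\int_0^\ell\big(\tilde\beta\,\M[\ee kXG_{t+js}]\big)(y-s\ee)\dd s .
\]
For the first term, let $G=G_{t+j\ell}$ and apply \eqref{frozen} to $(ij\Omega)^{-\kappa}G$ for $\kappa=1,\dots,40$. This yields
\[
\M[G]=(\ee\p_y)^{40}\M[(ij\Omega)^{-40}G]-\sum_{\kappa=1}^{40}(\ee\p_y)^{\kappa-1}\Big(\tilde\beta\,\M\big[\ee kX((ij\Omega)^{-\kappa}G)\big]\Big).
\]
By Cauchy's estimate on the disc, each $\ee\p_y$ gains a factor $|x|^{-\sigma}$ at $y-\ell\ee$. Since $40\sigma=N$, \eqref{reduce} follows.

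The trivial bound gives $\mathcal K_1(t)\lesssim\jb t$ for $|t|\le2\ell^2$. So \eqref{reduce} implies the rough estimate
\begin{equation}\label{rough}
|\M[Ae^{it\Omega}]|\lesssim\ell^3|x|^{-N}=\ell^{-17}\qquad\text{on }S_1,\quad|t|\le\ell^2 .
\end{equation}

\textbf{Step 3. Decay of the kernel.} We claim that for every observable $A(\hat u)$,
\begin{equation}\label{kerneldecay}
|\M[Ae^{it\Omega}](y)|\lesssim\jb t^{-3}\sup|A|\qquad\text{for }y\in S_1,\quad|t|\le\ell^2 .
\end{equation}
Note that $\jb t^{-3}\gtrsim\ell^{-6}$. The harmonics with $1\le|j|\le\ell$ are covered by \eqref{rough}, and those with $|j|>\ell$ are $O(e^{-c\ell})$. So let $A$ be radial with $|A|\le1$.

We evaluate $G=Ae^{it\Omega}$ at $u$ instead of $\hat u$. By \eqref{imO} this costs $O(\ell^2|x|^{-N})$. As $G$ is radial, \eqref{transport} becomes $\p_{y'}\M[G]=\beta'(y')\M[W\cdot\nabla G]$. We integrate it along the curve
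\[
\arg y'=\arg y-\sgn(t)\,\tfrac\delta2\big(|y'|^{-\sigma}-|y|^{-\sigma}\big),\qquad 2\le|y'|\le|y| .
\]
This curve satisfies \eqref{gap} with endpoint $y$. As in \eqref{pathint}, it follows that $\int|y'|^{N/2}|\beta'||\mathrm dy'|\lesssim1$. At the points that enter $\M(y')$, \eqref{KU} gives
\[
\arg\Omega=\sgn(t)\,\tfrac\delta2\big(|y'|^{-\sigma}-|y|^{-\sigma}\big)+O\big(\eta|y'|^{-N/2}+|x|^{-1/4}\big).
\]
If $|y'|\le|y|/2$, then $|e^{it\Omega}|\le\exp(-c|t||y'|^{-\sigma}|k|/\mu)$. By \eqref{trivial},
\[
|\M[G](y')|+|\M[W\cdot\nabla G](y')|\lesssim\jb t\,\jb{t|y'|^{-\sigma}}^{-4}\lesssim|y'|^{4\sigma}\jb t^{-3}.
\]
If $|y'|\ge|y|/2$, then $|e^{it\Omega}|\le\exp(C\ell^{-8}|k|/\mu)$. The same quantity is then $\lesssim\jb t\lesssim\ell^8\jb t^{-3}\lesssim|y'|^{16\sigma}\jb t^{-3}$. Since $16\sigma<N/2$, integration proves \eqref{kerneldecay}.

\textbf{Step 4. Conclusion.} Let $A$ be as in Step 2. With $\omega=\omega(\hat u,b_\infty)$,
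\[
\ee kX(\Omega^{-\kappa}G_t)=(\ee k)^{1-\kappa}\big[X(A\omega^{-\kappa})+it\,\ee k\,A\omega^{-\kappa}X\omega\big]e^{it\Omega}.
\]
We absorb the powers of $\ee k$ into the weight and apply \eqref{kerneldecay}. This gives $\mathcal K_0(t)\lesssim\jb t^{-2}$ for $|t|\le\ell^2$. Then \eqref{reduce} with $t=0$ gives $|\M[A](x)|\lesssim|x|^{-N}$, uniformly in $j$. Finally $g(u,b(x))=g(\hat u,b_\infty)+O(|x|^{-N})$, and we sum over the harmonics of $g(\cdot,b_\infty)$. Those with $|j|>\ell$ contribute $O(e^{-c\ell})$.
\end{proof}

\subsection{The adiabatic law on the whole line}

\begin{theorem}\label{adiabatic}
Assume \eqref{standing}. Let $0<w\le1$ and $|m(k,I)|\lesssim\min(|wk|^\alpha,|wk|^{-2})$. For every observable $g$, we have $\E_g[\beta]\in\X$ and
\[
|\E_g[\beta]|_{\gamma/2}\lesssim w^{\gamma/4},\qquad \|\E_g[\beta]\|\lesssim w^{-\gamma}.
\]
\end{theorem}

\begin{proof}
We first show that for a weight of scale $\mu$,
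\begin{equation}\label{single}
|\E_g|_{\gamma/2}\lesssim\epsilon_\mu:=\min(\mu^{-2N},\mu^{-\gamma/2}),\qquad \|\E_g\|\lesssim\mu^{-2N}+\mu^\gamma .
\end{equation}
Put $\Lambda=1+\mu^{-2N}$ and $\nabla_b=\p_b+W\cdot\nabla$.

\textbf{Step 1. Mean-zero observables.} If $\bar g=0$, then $\E_g=\M[g]$. Choose $g_1$ with $\bar g_1=0$ and $\omega\p_\theta g_1=g$. By \eqref{transport},
\[
\M[g]=\M[g_1/k]'-\beta'\M[\nabla_bg_1/k].
\]
Proposition \ref{mix}, the trivial bound and Cauchy's estimate now give
\begin{equation}\label{two}
|\M[g]|_0\lesssim\Lambda,\qquad |\M[g]|_1\lesssim\Lambda/\mu,\qquad \M[g]_\infty=0 .
\end{equation}
Taking a weighted geometric mean when $\mu\ge1$, we get $|\M[g]|_{\gamma/2}\lesssim\epsilon_\mu$.

\textbf{Step 2. Radial observables.} For a constant $b_*\in\C$ near $b_0$, let $P(x,b_*)=\M[g(\cdot,b_*)](x)-Q_g(b_*)$. This function vanishes at $-\infty$, and $\p_xP=\beta'\M[W\cdot\nabla g(\cdot,b_*)]$. By \eqref{meanzero}, Step 1 and \eqref{derbeta},
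\[
|\p_xP|\lesssim\epsilon_\mu e^{\re x}d^{\gamma/2-1}\ \text{ on }\Sigma_-,\qquad |\p_xP|\lesssim\epsilon_\mu|x|^{-2N}d^{\gamma/2}\Delta^{-1}\ \text{ on }S .
\]
We integrate along the standard path and along $[|x|/2,\infty)$, using \eqref{std}. The final segment contributes $O(\epsilon_\mu|x|^{-2N}\log(2|x|))$. Hence $|P(\cdot,b_*)|_0\lesssim\epsilon_\mu$. By Cauchy's estimate in $b_*$, the function $\E_g=P(x,b(x))$ also satisfies $|\E_g|_0\lesssim\epsilon_\mu$.

\textbf{Step 3. The derivative.} For any observable,
\[
\E_g'=\M[k\omega\p_\theta g]+\beta'\big(\M[\nabla_bg]-Q_g'(b)\big).
\]
The second term is $O(1)$ in $|\cdot|_{1-\gamma}$. By \eqref{two}, the first is $O(\mu\Lambda)$ in $|\cdot|_0$ and $O(\Lambda)$ in $|\cdot|_1$. So it is $O(\mu^\gamma\Lambda)$ in $|\cdot|_{1-\gamma}$. This proves \eqref{single}.

\textbf{Step 4. Summation.} For $|\arg k|<\phi_0$, the integral $\int_0^\infty e^{-k/\mu-\mu/k}\,\mathrm d\mu/\mu$ is a positive constant. Thus $m=\int_0^\infty a_\mu m_\mu\,\mathrm d\mu/\mu$, where $m_\mu$ has scale $\mu$ and $a_\mu\lesssim\min((w\mu)^\alpha,(w\mu)^{-2})$. We integrate \eqref{single} against $a_\mu\,\mathrm d\mu/\mu$. For the first estimate we use $a_\mu\lesssim(w\mu)^{\gamma/4}$ and $2N<\gamma/4<\gamma/2$. For the second we use $2N<\alpha$ and $\gamma<2$.
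\end{proof}

\section{Steady Solutions}\label{sec:steady}

\subsection{Construction}

We return to the weight $m(wk,I)$ with $m$ given by \eqref{weight}. Insert $\beta=\e\psi/q$ into \eqref{closed}. Since $(B_1/B_*)^2=1-\e$, we obtain
\begin{equation}\label{psieq}
\mathcal D_\e\psi=\psi-\psi^2+R[\psi],
\end{equation}
where
\[
R[\psi]=\frac q{\e^2}\Big\{\big(Q(b_0+\beta)-Q(b_0)-\beta+q\beta^2\big)+\big(\E_{n_3}[\beta]+\e\mathcal D_\e\beta\big)\Big\}.
\]
By Lemma \ref{kernel}, the inverse of $1+\mathcal D_\e$ is $\Gamma_\e=\frac\e{1+\e}+G_\e*$. The convolution is taken along the standard path. It is enough to solve
\begin{equation}\label{fixed}
\psi=\Gamma_\e(2\psi-\psi^2)+h
\end{equation}
with $\psi\in\X$ and $h=\Gamma_\e R[\psi]$. Indeed, \eqref{psieq} then follows by taking two-sided Laplace transforms in $0<\re\lambda<1$.

\begin{lemma}\label{remainder}
Let $\psi\in\X$ be real with $\|\psi\|\le C_*$. For small $\e$, the function $h=\Gamma_\e R[\psi]$ is a real element of $\X$, and $h=O(e^{2x})$ at $-\infty$. Moreover $\|h\|\to0$ as $\e\to0$, uniformly in $\psi$.
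\end{lemma}

\begin{proof}
The first bracket in $R$ is $O(\e^3)$ in $\X$, and $O(e^{3x})$ at $-\infty$. The function $\zeta\mapsto\E_{n_3}[\zeta\beta]$ is holomorphic for $|\zeta|<\eta/\|\beta\|$ and vanishes at $\zeta=0$. By Lemma \ref{lin}(b), the second bracket is its Taylor remainder of second order at $\zeta=1$. By Cauchy's estimate in $\zeta$, it obeys the bounds of Theorem \ref{adiabatic} with an extra factor $C\|\beta\|^2$. It is a power series in $e^x$ and is $o(e^x)$, so it is $O(e^{2x})$. Hence
\[
|R|_{\gamma/2}\lesssim\e+w^{\gamma/4},\qquad \|R\|\lesssim w^{-\gamma}.
\]
By \eqref{smoothing}, $\|h\|\lesssim\e w^{-\gamma}+\e+w^{\gamma/4}$. This tends to $0$ because $\e\approx w^\alpha$.
\end{proof}

\begin{prop}\label{profile}
There are $x_0$, $\delta$, $\e_1$ and $C_*$ with the following property. Let $\e\le\e_1$, and let $h\in\X$ be real with $h=O(e^{2x})$ and $\|h\|\le\e_1$. Then \eqref{fixed} has a unique solution $\psi\in\X$ with $\psi=e^{x-x_0}+O(e^{2x})$. It is real and $\|\psi\|\le C_*$. As $\e+\|h\|\to0$, it converges to $\psi_*=\Psi(\cdot-x_0)$ uniformly on $\R$.
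\end{prop}

\begin{proof}
We have $D_\e(1)=1$ and $D_\e(j)>1$ for $j\ge2$. So \eqref{fixed} determines the coefficients of $e^{jx}$, $j\ge2$, recursively. This gives uniqueness and reality.

\textbf{Step 1. The half-plane.} Put $\psi=e^{x-x_0}+\psi_2$. Then \eqref{fixed} reads $(1-2\Gamma_\e)\psi_2=h-\Gamma_\e\psi^2$. We work with periodic holomorphic functions on $\Sigma_-$, normed by $\sup|e^{-2x}\psi_2|$. On this space $\p^{-\alpha}$ has norm $2^{-\alpha}$, so $1-2\Gamma_0$ has the bounded inverse $1+2\sum_{j\ge1}\p^{-j\alpha}$. By Lemma \ref{kernel}, $\Gamma_\e\to\Gamma_0$ in operator norm. For a fixed large $x_0$ and small $\e_1$, the contraction principle gives a solution on $\Sigma_-$. It converges uniformly to $\psi_*$ as $\e+|h|_0\to0$.

\textbf{Step 2. Lines through the origin.} Let $x=se^{i\phi}$ with $|\phi|<2\delta$. As long as this line stays in $\Sigma$, \eqref{fixed} is a Volterra equation in $s$ with kernel $e^{i\phi}G_\e(te^{i\phi})$. Its solution is known for $s\le0$. The local term $\frac\e{1+\e}(2\psi-\psi^2)$ has a small Lipschitz constant, so the solution continues while $|\psi|\le2$.

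By Lemma \ref{kernel} there is $A\ge1+\int_0^\infty|G_\e(te^{i\phi})|(1+t)^N\dd t$, independent of $\e$ and $\phi$. Let $0<\varsigma\le1/(4A)$. Choose $T_0$ so that $|1-\psi_*|\le\varsigma/2$ on $[T_0,\infty)$. Then choose $T>T_0$ so that $9\int_{T-T_0}^\infty|G_\e(te^{i\phi})|\dd t\le\varsigma/4$.

The kernel tends to $G_0$ in $L^1$ as $(\e,\phi)\to0$. By continuous dependence, $|\psi(se^{i\phi})-\psi_*(s)|<\varsigma/2$ for $s\le T$, provided that $\delta$ and $\e_1$ are small. For $s\ge T$ we write \eqref{fixed} as
\[
1-\psi=\Gamma_\e(1-\psi)^2-h .
\]
If $|1-\psi|\le\varsigma$ on $[T_0,s]$, the right side at $s$ is at most $\varsigma/4+A\varsigma^2+|h|_0<\varsigma$. So $\psi$ exists on the whole line in $\Sigma$, and $|1-\psi|\le\varsigma$ for $s\ge T_0$.

We fix $\delta$ and $\e_1$ by taking $\varsigma=1/(4A)$. The same argument with $\phi=0$ and $\varsigma\to0$ proves the uniform convergence on $\R$. The function $t\mapsto\psi(tx)$ solves an equation in $C[0,1]$ that depends holomorphically on $x$. Its linearization is a small perturbation of the identity plus a Volterra operator, and hence is invertible. So $\psi$ is holomorphic on $\Sigma$. By Cauchy's theorem it solves \eqref{fixed} with the standard path.

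\textbf{Step 3. The norm.} Let $\psi_\infty$ be the root near $1$ of $\psi_\infty=2\psi_\infty-\psi_\infty^2+h_\infty$. Then
\[
\psi-\psi_\infty=\Gamma_\e\big[(2-\psi-\psi_\infty)(\psi-\psi_\infty)\big]+h-h_\infty ,
\]
and $|2-\psi-\psi_\infty|\le2\varsigma$ for $s\ge T_0$. On each line, $Z=\sup_{s\le s_1}(1+s_+)^N|\psi-\psi_\infty|$ therefore satisfies $Z\le C+2A\varsigma Z\le C+Z/2$, for every $s_1$. Thus $|\psi|_0\le C$. Finally,
\[
\Big(1-\frac{2\e(1-\psi)}{1+\e}\Big)\psi'=\big(G_\e*(2\psi-\psi^2)\big)'+h',
\]
and \eqref{smoothing} gives $|\psi'|_{1-\gamma}\le C$.
\end{proof}

\subsection{Proof of the Main Theorem: Existence}

Let $\mathcal C=\{\psi\in\X:\ \psi\text{ real},\ \|\psi\|\le C_*\}$. This set is convex. By Montel's theorem it is compact for locally uniform convergence on $\Sigma$. For $\psi\in\mathcal C$, let $\mathcal T\psi$ be the solution from Proposition \ref{profile} with $h=\Gamma_\e R[\psi]$. By Lemma \ref{remainder}, $\mathcal T$ maps $\mathcal C$ into itself when $\e$ is small.

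The map $\mathcal T$ is continuous. If $\psi_j\to\psi$ in $\mathcal C$, then $\psi_j'\to\psi'$ in $L^1(\R)$ by \eqref{derbeta}. So the real trajectories converge. By dominated convergence, $R[\psi_j]$ and $\Gamma_\e R[\psi_j]$ converge pointwise and boundedly on $\R$. Every limit point of $\mathcal T\psi_j$ then solves \eqref{fixed} with $h=\Gamma_\e R[\psi]$, and equals $\mathcal T\psi$ by uniqueness.

The Schauder--Tychonoff theorem gives a fixed point $\psi$. It solves \eqref{psieq}, and hence \eqref{ampere}. Part (1) follows with $\Psi_\e=\psi(\cdot+x_0)$. Since $|I-I_0|\lesssim\int_{-\infty}^x|\beta'|\lesssim\e\min(1,e^x)$, we have $p_1\ge c|p|$ on the support of $f$, and $f\to F_0$ uniformly at $-\infty$.

It remains to check that $f$ is smooth. In the variables $t=s/k$ and $\tilde u=e^{-ktJ}u$, the real trajectories solve
\[
\frac{\mathrm dy}{\mathrm dt}=\frac1{\omega(\tilde u,b(y))},\qquad \frac{\mathrm d\tilde u}{\mathrm dt}=\frac{\beta'(y)}\omega\,e^{-ktJ}W(e^{ktJ}\tilde u,b(y)).
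\]
Start from $(x,u)$ at $t=0$ and let $t\to-\infty$. All derivatives in $(y,\tilde u,k)$ of the second right side are $O(e^{ct})$, uniformly in $k$. Those of the first are bounded, and they are $O(e^{ct})$ if they involve $\p_y$. By Gronwall's inequality, $I_0$ is a smooth function of $(x,k,u)$, and its derivatives are bounded uniformly in $k$, locally in $x$. As $F$ vanishes to infinite order at $r=0$, $f$ is smooth on $\R\times\R^3$. \qed

\section{Asymptotic Behavior of Solutions as $x\to+\infty$}\label{sec:asym}

We complete the proof of Theorem \ref{main}.

\textbf{Step 1. The weak limit.} The functions $(k,u)\mapsto m(wk,I_0(x,k,u))$ are bounded, uniformly in $x$. Test them against $k^je^{-k-1/k}g(u)$, where $j\ge0$ and $g$ is a polynomial. These products span a dense subspace of $L^1((0,\infty)\times\mathbb D,\,\mathrm dk\dd u/k)$, because an exponentially decaying density is determined by its moments.

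By Theorem \ref{adiabatic}, each test integral converges as $x\to+\infty$. By Proposition \ref{mix}, the limit is $0$ if $\bar g=0$. So there is a weak-$*$ limit $m_\infty(k,I)$, and it is radial. Since $b(x)\to b_\infty$, $f$ converges weak-$*$ to a function $F_\infty$ that is gyrotropic about $B^\infty$. The bound $f\le F(|p|,1)$ upgrades this to the convergence in part (2).

The quantities \eqref{flux} are independent of $x$, by \eqref{VM}. So they agree at the two ends.

\textbf{Step 2. Compression and Mach number.} We have $\beta_\infty=\frac\e q(1+o(1))>0$, and hence $|B^\infty|>|B^0|$. Theorem \ref{adiabatic} and Schwarz's lemma in $\zeta$ give
\begin{equation}\label{down}
\M[g](+\infty)=Q_g(b_\infty)+O(w^{\gamma/4}\e).
\end{equation}
The density is $\M[1/n_1]$ for the weight $r^3F$, which also satisfies the hypothesis of Theorem \ref{adiabatic}. The mean of $1/n_1$ is $\bb/\sqrt{1-2I\bb}$, and its $b$-derivative at $b_0$ is positive. So $\int F_\infty-\int F_0\ge c\e$.

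As in Lemma \ref{lin}, $M_\infty^2=M^2\M[\p_b^2H](+\infty)$. By \eqref{down},
\[
M_\infty^2=M^2\big(Q'(b_\infty)+o(\e)\big)=(1+\e)(1-2\e)+o(\e)=1-\e+o(\e).
\]

\textbf{Step 3. Entropy.} Fix $k>0$ and $a=0$. Along \eqref{code}, the action converges to a limit $I_\infty(k,u_0)$ as $s\to\infty$. This limit is real analytic in $u_0$. Indeed, let $u_0$ be complex and close to $\mathbb D$. A continuity argument as in Step 1 of Lemma \ref{orbit} shows that the orbit stays in $\{\re y\le1\}\cup\{|\arg y|<\delta/2\}$. In that sector $|\beta'|\lesssim\e\jb y^{-1-N}$, so the convergence is uniform in $u_0$.

The map $u_0\mapsto u(x)$ preserves area and changes $I$ by $O(\e)$. Let $\varphi$ be continuous and supported in a fixed small neighbourhood of $[0,I_*]$. For almost every $k$, letting $x\to\infty$ gives
\[
\int m_\infty(k,I)\varphi(I)\dd u=\int_{\mathbb D}m(wk,I_0)\varphi(I_\infty)\dd u_0,\qquad \int\varphi(I)\dd u=\int_{\mathbb D}\varphi(I_\infty)\dd u_0 .
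\]
So $m_\infty(k,I_\infty)$ is the conditional expectation of $m(wk,I_0)$ given $I_\infty$. Jensen's inequality gives $\int F_\infty\log F_\infty\dd z\le\int F_0\log F_0\dd z$ on almost every sphere $|p|=r$.

Equality requires that $m(wk,I_0)$ be almost everywhere a function of $I_\infty$. This forces $\mathrm dI_0\wedge\mathrm dI_\infty=0$ on $\{0<I_0<I_*\}$, since otherwise $m$ and $I_\infty$ would be local coordinates. Then $I_\infty$ is constant on the circle $I_0=I_*/2$.

This fails for small $k$. On $|x|\le T$ the point $z$ moves by $O(kT)$, by \eqref{zode}. At $x=-T$ we have $u=u_0+O(kT+e^{-T})$. After $x=T$ the action changes by $O(T^{-N})$. Hence, uniformly in $u_0$,
\[
I_\infty(k,u_0)\to I\big(z(u_0,b_0),b_\infty\big)\qquad\text{as }k\to0 .
\]
The right side is a strictly monotone function of $n\cdot B^\infty$. It is not constant on a circle around $B^0$, because $B^\infty$ is not parallel to $B^0$. So the inequality is strict for almost all large $r$. Integrating it against $\mathsf v(r)r^2\dd r$ proves \eqref{entropy}. \qed

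\appendix
\section{The Fractional Burgers Profile and its Green's Function}

Let $D_0(\lambda)=\lambda^\alpha$.

\begin{lemma}\label{kernel}
We have $D(\lambda)\sim c\lambda^\alpha$ as $\lambda\to0$, with $c>0$. There is $\phi_1>0$ such that, for small $\e\ge0$, the function $(1+D_\e)^{-1}-\frac\e{1+\e}$ is the Laplace transform of a function $G_\e$ holomorphic in $|\arg t|\le\phi_1/2$. In this sector,
\begin{equation}\label{Gbound}
|G_\e(t)|\lesssim\min(|t|^{\alpha-1},|t|^{-\alpha-1}),
\end{equation}
and $G_\e\to G_0$ locally uniformly as $\e\to0$. If $\delta\ll\phi_1$, then
\begin{equation}\label{smoothing}
\|G_\e*g\|\lesssim|g|_{\gamma/2}.
\end{equation}
\end{lemma}

\begin{proof}
Rotating the contour in \eqref{rho} continues $D$ to $|\arg\lambda|<\frac\pi2+\phi_0$. In closed subsectors, $1-D=O(|\lambda|^{-2})$ at infinity. By dominated convergence, $D\sim\rho_0\lambda^\alpha\int_0^\infty\frac{\xi^{\alpha-1}}{1+\xi^2}\dd\xi$ at zero.

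We have $D>0$ on $(0,\infty)$ and $\im D>0$ for $0<\arg\lambda<\frac\pi2$. Also $\im D(i\xi)=\frac\pi2\rho(\xi)>0$ for $\xi>0$. Since $\alpha<2$, compactness gives $\phi_1>0$ such that
\[
|\arg D|\le\pi-\phi_1,\qquad |D|\approx\min(1,|\lambda|^\alpha)\qquad\text{for }|\arg\lambda|\le\tfrac\pi2+\phi_1 .
\]
In this sector $|1+D_\e|\approx1+\min(|\lambda|^\alpha,1/\e)$ and $D_\e\to D_0$. Hence
\[
\hat G_\e(\lambda):=\frac1{1+D_\e}-\frac\e{1+\e}=\frac{1-D(w\lambda)}{(1+\e)(1+D_\e)}
\]
satisfies $|\hat G_\e|\lesssim|\lambda|^{-\alpha}$ and $|\hat G_\e(\lambda)-\hat G_\e(0)|\lesssim|\lambda|^\alpha$.

Put $G_\e(t)=\frac1{2\pi i}\int\hat G_\e(\lambda)e^{\lambda t}\dd\lambda$. The contour consists of the rays $\arg\lambda=\pm(\frac\pi2+\phi_1)$, joined by an arc of radius $1/|t|$. Constants integrate to zero on this contour, so the two bounds give \eqref{Gbound}. Dominated convergence gives $G_\e\to G_0$.

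For \eqref{smoothing} we use $(G_\e*g)'=G_\e*g'$ and $|g'|_{1+\gamma/2}\lesssim|g|_{\gamma/2}$. The part $|x-y|\ge1$ of the standard path is controlled by \eqref{Gbound}, because $N<\alpha$. On the part $|x-y|\le1$ we use \eqref{std} and the bounds
\[
\int_0^1t^{\alpha-1-\gamma/2}\dd t\lesssim1,\qquad \int_0^1t^{\alpha-1}(d+t)^{-1-\gamma/2}\dd t\le d^{\gamma-1}\int_0^1t^{\alpha-1-3\gamma/2}\dd t\lesssim d^{\gamma-1}.\qedhere
\]
\end{proof}

For $\alpha=1$, the solution of \eqref{Psi} is $(1+e^{-x})^{-1}$. For $\alpha<1$, see \cite{AHS}. The following argument covers the whole range.

\begin{lemma}\label{burgers}
For $0<\alpha<2$, problem \eqref{Psi} has a solution. It satisfies $0<\Psi<\frac32$ and $\Psi=G_0*(2\Psi-\Psi^2)$.
\end{lemma}

\begin{proof}
The operator $\p^{-\alpha}$ fixes $e^x$ and has norm $2^{-\alpha}$ for the weight $e^{2x}$. So the contraction principle solves $\Psi=\p^{-\alpha}(\Psi-\Psi^2)$ near $-\infty$, with $\Psi=e^x+O(e^{2x})$. This Volterra equation has a smooth solution as long as $\Psi$ stays bounded. Comparing Laplace symbols shows that it is equivalent to $\Psi=G_0*(2\Psi-\Psi^2)$.

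Let $g_x=\Psi'\mathbf 1_{(-\infty,x)}$. By causality, $\p^\alpha\Psi=\p^{\alpha-1}g_x$ on $(-\infty,x)$. Multiply \eqref{Psi} by $\Psi'$ and integrate. Plancherel's theorem gives
\begin{equation}\label{diss}
\frac{\Psi(x)^2}2-\frac{\Psi(x)^3}3=\frac{\sin(\pi\alpha/2)}{2\pi}\int_\R|\xi|^{\alpha-1}|\hat g_x(\xi)|^2\dd\xi>0 .
\end{equation}
Hence $0<\Psi<\frac32$, and the solution is global. It is uniformly continuous because $G_0\in L^1$.

Letting $x\to\infty$ in \eqref{diss}, we get $\widehat{\Psi'}\in L^2(|\xi|^{\alpha-1}\mathrm d\xi)$ by weak compactness. Let $\varphi$ be a test function. As $\alpha<2$, the product $\widehat{\Psi'}\hat\varphi$ is integrable, so $\Psi'*\varphi\to0$ at infinity. Every locally uniform limit of $\Psi(\cdot+x_j)$ with $x_j\to\infty$ is therefore a constant $c$, and $c=2c-c^2$. By continuity, $\Psi$ tends to $0$ or to $1$. If the limit were $0$, then \eqref{diss} and weak lower semicontinuity would give $\Psi'\equiv0$, which is false.
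\end{proof}

\end{document}
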